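\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\title[Large planar shock waves with large perturbation]{Stability of Planar Shock Waves of Arbitrary Strength for the Three-Dimensional Compressible Navier--Stokes System with Large Initial Perturbation}
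\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every planar viscous shock wave of the three-dimensional isentropic Navier--Stokes equations with constant viscosity coefficients is time-asymptotically stable, up to a shift, under large three-dimensional perturbations in a thin periodic channel. The shock strength, the adiabatic exponent $\gamma>1$ and the size of the perturbation are arbitrary. The admissible width depends on them, but not on any derivative of the initial density. The strong solution is global, has uniformly bounded and uniformly positive density, becomes planar exponentially fast, and converges uniformly to the shifted profile. Equivalently, the result holds in a fixed channel for large viscosity. The key idea is to introduce an auxiliary specific volume driven by the mean stress. It has an exact effective velocity and satisfies a variational relative entropy estimate that survives large transverse oscillations of the density.
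\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The models}
We study the isentropic compressible Navier--Stokes equations
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=\mu\Delta u+(\mu+\lambda)\nabla\dv u,
\end{cases}
\qquad (\rho,u)|_{t=0}=(\rho_0,u_0),
\end{equation}
for $x=(x_1,x')$ in the channel $\Omega_\eps=\R\times(\R/\eps\mathbb Z)^2$, where $0<\eps\le1$. The unknowns are the density $\rho>0$ and the velocity $u=(u_1,u')$, and $p=\rho^\gamma$ with $\gamma>1$. The viscosity coefficients are constants with $\mu>0$ and $\mu+\lambda\ge0$, which includes the physical range. We choose units in which $2\mu+\lambda=1$.

Fix any two densities $0<\rho_+<\rho_-$, and set
\[
v_\pm=\frac1{\rho_\pm},\qquad p_\pm=\rho_\pm^\gamma,\qquad s=\sqrt{\frac{p_--p_+}{v_+-v_-}},\qquad u_\pm=-sv_\pm,\qquad P_*=p_\pm+s^2v_\pm .
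\]
The states $(\rho_\pm,u_\pm e_1)$ form a standing Lax shock of the Euler system. Up to a reflection and a Galilean transformation, every Lax shock with normal $e_1$ is of this form. The associated viscous shock wave $(\bar\rho,\bar ue_1)(x_1)$ is the steady solution of \eqref{ns} defined by
\begin{equation}\label{profile}
\bar\rho\bar u=-s,\qquad \frac{d\bar u}{dx_1}=-s\bar u+\bar\rho^\gamma-P_*,\qquad \bar\rho(\pm\infty)=\rho_\pm,\qquad\bar\rho(0)=\sqrt{\rho_-\rho_+}.
\end{equation}

\subsection{The main results}
Norms are normalized by the area of the cross section, so that
\[
\|\varphi\|_r^r=\eps^{-2}\int_{\Omega_\eps}|\varphi|^r,\qquad \|\varphi\|=\|\varphi\|_2 .
\]
We write $\av\varphi$ for the mean of $\varphi$ with respect to $x'$, and $\widetilde\varphi=\varphi-\av\varphi$. A \emph{strong solution} on $[0,T]$ is a solution with $\inf\rho>0$ and
\begin{gather*}
\rho-\bar\rho\in C([0,T];H^1\cap W^{1,6}),\qquad u-\bar ue_1\in C([0,T];H^2)\cap L^2(0,T;W^{2,6}),\\
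u_t\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1).
\end{gather*}

\begin{theorem}\label{main}
Let $\gamma>1$, $0<\rho_+<\rho_-$ and $M\ge1$ be arbitrary. There are positive constants $\eps_0,c_0,C_0$, depending only on $\gamma,\mu,\rho_\pm$ and $M$, with the following property. Suppose that $0<\eps\le\eps_0$, $\rho_0-\bar\rho\in H^1\cap W^{1,6}(\Omega_\eps)$, $u_0-\bar ue_1\in H^2(\Omega_\eps)$, and
\begin{equation}\label{data}
\inf\rho_0\ge\frac1M,\qquad
\sum_{n\in\mathbb Z}\ \sup_{n\le x_1\le n+1}\big|(\rho_0-\bar\rho,\,u_0-\bar ue_1)\big|^2\le M^2,\qquad \eps\|\nabla u_0\|\le M .
\end{equation}
Then \eqref{ns} has a unique global strong solution. It satisfies
\begin{gather}
C_0^{-1}\le\rho\le C_0,\qquad E(t):=\inf_{Y\in\R}\big\|(\rho,u)(t)-(\bar\rho,\bar ue_1)(\cdot-Y)\big\|\le C_0\qquad(t\ge0),\label{bounds}\\
\|(\widetilde\rho,\widetilde u)(t)\|_\infty\le C_0e^{-c_0t}\qquad(t\ge1).\label{planar}
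\end{gather}
Moreover, there is a smooth shift $X(t)$ such that
\begin{equation}\label{conv}
\lim_{t\to\infty}\ \sup_{x\in\Omega_\eps}\big|(\rho,u)(t,x)-(\bar\rho,\bar ue_1)(x_1-X(t))\big|=0,\qquad \lim_{t\to\infty}\frac{dX}{dt}=0 .
\end{equation}
\end{theorem}

A change of scale gives a statement in a fixed channel.

\begin{corollary}\label{cor}
Fix any shock, and any $(\phi,\psi)\in H^2(\Omega_1)$ with $\inf\phi>-\rho_+$. Consider \eqref{ns} in $\Omega_1$ with viscosity coefficients $(\nu\mu,\nu\lambda)$. Let the data be $(\bar\rho,\bar ue_1)(x_1/\nu)$ plus either $(\phi,\psi)(x)$ or $(\phi,\psi)(x_1/\nu,x')$. For all sufficiently large $\nu$, the strong solution is global and converges uniformly to $(\bar\rho,\bar ue_1)((x_1-X(t))/\nu)$ for some shift with $dX/dt\to0$.
\end{corollary}

\begin{remark}
The data need not be close to planar data. For any $(\phi,\psi)\in H^2(\Omega_1)$ with $\inf(\bar\rho+\phi)>0$, the perturbation $(\phi,\psi)(x_1,x'/\eps)$ satisfies \eqref{data} with $M$ independent of $\eps$. The density and all three velocity components may therefore vary by arbitrarily large amounts across the channel. No zero-mass or $L^1$ condition is imposed. Two-dimensional flows are included. For planar data the width plays no role, so in our regularity class the conclusion of \cite[Theorem 1.1]{ZZ} holds with no restriction on the shock strength.
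\end{remark}

\begin{remark}
We do not remove the condition $\eps\le\eps_0$ or its dependence on $M$. Without such a condition, Theorem \ref{main} would assert global regularity for general large data in three dimensions. We also do not claim that $X(t)$ converges, since for nonintegrable perturbations this can fail already in one dimension \cite{WY}.
\end{remark}

\subsection{Former related results and main ideas}
In one dimension, the stability of weak shocks under small perturbations goes back to Matsumura--Nishihara \cite{MN} and Goodman \cite{Go}. Strong shocks under small perturbations were treated in \cite{MZ} under a spectral condition, and in \cite{VY,HH} by means of the effective velocity. The method of $a$-contraction with shifts of Kang--Vasseur \cite{KV} allows large perturbations of weak shocks for certain density-dependent viscosities.

For constant viscosity, Zhang--Zhao \cite{ZZ} proved stability under large $H^1$ perturbations when the shock is weak in terms of the data. Their paper is our starting point. Wu--Yuan \cite{WY} allow any strength, for perturbations of small relative energy. The closest work to ours is that of Mei--Yuan \cite{MY}. They treat arbitrary strength and arbitrary perturbations in one dimension, for viscosities proportional to $\rho^\alpha$ with $0<\alpha\le\gamma$. Their method is to minimize a weighted relative entropy over all monotone deformations of the profile.

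Much less is available in several dimensions. Wang--Wang \cite{WW} proved the stability of weak planar shocks in $\R\times\mathbb T^2$ under small perturbations. Small perturbations in the whole space are considered in \cite{HX,WS}, an inviscid limit in two dimensions in \cite{CCVW}, and the spectrum of strong shocks is studied numerically in \cite{HLZ}. Global regularity in thin domains originates with Raugel--Sell \cite{RS} for incompressible fluids. For dimension reduction in compressible flow, see \cite{BFN}. We know of no earlier multidimensional result on the time-asymptotic stability of shocks for \eqref{ns} in which both the shock and the perturbation are large.

There are two main difficulties. First, the estimates for strong shocks in \cite{VY,HH,MY} rest on the effective velocity, which contains a derivative of the density. With constant viscosity coefficients in three dimensions, this quantity has no closed equation. Second, thinness damps the transverse variation of the velocity quickly, but not that of the density. The latter decays at a rate proportional to the pressure, as in Serre's description of density oscillations \cite{Se}. This rate depends on the lower bound of the density. That bound depends on the energy, and the energy is in turn affected by the oscillation. A perturbation argument around the one-dimensional system is therefore circular.

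To deal with the first difficulty, we pass to the mass coordinate $\xi$ of the cross-sectional means. There the mean volume $v$ and the mean velocity $U$ satisfy $v_t=U_\xi$ and $U_t+\Sigma_\xi=0$ for some stress $\Sigma$. We \emph{define} an auxiliary volume $z$ by
\[
(\log z)_t=z^{-\gamma}-\Sigma .
\]
For planar flows, this is the equation of $v$ itself used in \cite{KS}. For any flow, $h=U-(\log z)_\xi+\text{const}$ satisfies $h_t+(z^{-\gamma})_\xi=0$ exactly. The three-dimensional effects are thus collected in the ratio $K=v/z$.

To deal with the second difficulty, we choose $1/z$ above the density at $t=0$. Up to small errors, this ordering persists and gives $K\ge1$. We then use the functional of Mei--Yuan, extended to the endpoint $\alpha=0$ and modified by the factor $K$ and a static correction. Because of the ordering, the oscillation can increase this functional only where the auxiliary pressure is below the reference pressure. An estimate along each particle path bounds the increase without using any lower bound on the density. This breaks the circle.

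The remaining tools are the estimates of Hoff \cite{Ho}, used here with constants independent of $\eps$, and the corrected density equation of Lions and Desjardins \cite{Li,De}.

\subsection{Outline of this paper and notations}
Section 2 collects some inequalities and constructs the auxiliary volume and the comparison wave. Section 3 contains the a priori estimates. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 4.

\smallskip\noindent\textit{Notations.} The constants $C,c>0$ depend only on $\gamma,\mu,\rho_\pm$ and $M$. The constants $C_N,c_N>0$ may also depend on a parameter $N$. None of them depends on $\eps$ or $T$. From now on, $dx$ denotes $\eps^{-2}$ times Lebesgue measure on $\Omega_\eps$, and integrals in $d\xi$ are over $\R$. We put
\[
\dot\varphi=\varphi_t+u\cdot\nabla\varphi,\qquad G=\dv u-p,\qquad \omega=\curl u,\qquad \beta=1-\frac1\gamma ,
\]
so that the momentum equation reads $\rho\dot u=\nabla G-\mu\curl\omega$. Finally,
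\[
Q(z)=\frac{z^{1-\gamma}}{\gamma-1},\qquad Q(z|V)=Q(z)-Q(V)+V^{-\gamma}(z-V)\ge0 .
\]

\section{Preliminary}

\subsection{Properties of viscous shock wave}
Let $\tau_\pm=\gamma\log v_\pm$, and define
\begin{equation}\label{F}
F(\tau)=\frac\gamma s\big(P_*-e^{-\tau}-s^2e^{\tau/\gamma}\big).
\end{equation}

\begin{lemma}\label{lem-profile}
On $[\tau_-,\tau_+]$ we have $F(\tau)\ge c\min\{\tau-\tau_-,\tau_+-\tau\}$. Problem \eqref{profile} has a unique solution. It is strictly monotone, and it tends exponentially to its end states together with its derivatives. In the variable $\xi=\int_0^{x_1}\bar\rho$, the functions $\bar V=1/\bar\rho$, $\bar P=\bar\rho^\gamma$ and $\bar\tau=-\log\bar P$ satisfy
\[
\bar\tau_\xi=F(\bar\tau),\qquad \bar\tau(0)=\tfrac12(\tau_-+\tau_+).
\]
\end{lemma}
\begin{proof}
The function $F$ is strictly concave and vanishes at $\tau_\pm$, so these zeros are simple. In the variable $\xi$, \eqref{profile} becomes the stated scalar equation.
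\end{proof}

\subsection{Useful inequalities}
For a vector field $\varphi$, put $\cT\varphi=\Delta^{-1}\dv\widetilde\varphi$.

\begin{lemma}\label{lem-ineq}
Uniformly in $\eps$, we have
\begin{gather}
\|\widetilde\varphi\|\le C\eps\|\nabla\widetilde\varphi\|,\qquad \|\widetilde\varphi\|_6\le C\eps^{2/3}\|\nabla\widetilde\varphi\|,\qquad\|\av\varphi\|_\infty^2\le\|\varphi\|\|\nabla\varphi\|,\label{i1}\\
\|\widetilde\varphi\|_\infty\le C\eps^{1-1/r}\|\nabla\varphi\|_r\quad(r=4,6),\qquad\|\widetilde\varphi\|_\infty\le C\eps^{1/2}\|\widetilde\varphi\|^{1/4}\|\nabla\varphi\|_6^{3/4},\label{i2}\\
\|\varphi\|_4^4\le C\|\varphi\|^3\|\nabla\varphi\|+C\eps^2\|\varphi\|\|\nabla\varphi\|^3,\qquad
\|\varphi\|_6\le C\|\varphi\|^{2/3}\|\nabla\varphi\|^{1/3}+C\eps^{2/3}\|\nabla\varphi\|,\label{i3}\\
\|\cT\varphi\|\le C\eps\|\widetilde\varphi\|,\qquad\|\nabla\cT\varphi\|+\|\cT\partial_i\varphi\|\le C\|\varphi\|.\label{i4}
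\end{gather}
For a strong solution and $2\le r\le6$,
\begin{equation}\label{CZ}
\|\nabla u\|_r\le C(\|\dv u\|_r+\|\omega\|_r),\qquad\|\nabla G\|_r+\|\nabla\omega\|_r\le C\|\rho\dot u\|_r .
\end{equation}
\end{lemma}
\begin{proof}
On $\Omega_1$, the estimates for $\widetilde\varphi$ are the Poincar\'e, Sobolev and Gagliardo--Nirenberg inequalities for functions with zero cross-sectional mean. The powers of $\eps$ come from the dilation $x\mapsto x/\eps$. The estimate for $\av\varphi$ is one-dimensional, and \eqref{i3} follows from \eqref{i1} by interpolation. Plancherel's theorem gives \eqref{i4}. Finally, \eqref{CZ} expresses the $L^r$ boundedness of the Riesz transforms, which is invariant under dilation.
\end{proof}

\subsection{Construction of the auxiliary volume}
Let $(\rho,u)$ be a strong solution on $[0,T]$ with data satisfying \eqref{data}. Define
\[
\varrho=\av\rho,\quad m=\av{\rho u_1},\quad v=\frac1\varrho,\quad U=\frac m\varrho,\quad j=U-\av{u_1}=\frac{\av{\rho\widetilde u_1}}\varrho,\quad R=\av{\rho(u_1-U)^2}.
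\]
We introduce the mass coordinate $\xi(t,x_1)$ by $\partial_1\xi=\varrho$, $\partial_t\xi=-m$ and $\xi(0,0)=0$. Functions of $(t,x_1)$ are identified with functions of $(t,\xi)$. For such functions, the subscript $t$ means differentiation at fixed $\xi$. Averaging \eqref{ns} over the cross section gives
\begin{equation}\label{mean}
v_t=U_\xi,\qquad U_t+\Sigma_\xi=0,\qquad \Sigma=R-\av G=R+\av p-\partial_1\av{u_1}.
\end{equation}

Choose a smooth function $0\le\chi\le1$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Put
\[
r_0(x_1)=\bar\rho(x_1)+\sum_{n\in\mathbb Z}d_n\chi(x_1-n),\qquad d_n=\sup_{|x_1-n|\le1}|\rho_0-\bar\rho| .
\]
Then $r_0\ge\rho_0$. The \emph{auxiliary volume} $z(t,\xi)$ is the solution of
\begin{equation}\label{z}
(\log z)_t=z^{-\gamma}-\Sigma,\qquad z|_{t=0}=1/r_0 .
\end{equation}
We set
\begin{equation}\label{aux}
\pi=z^{-\gamma},\qquad q=(\log z)_\xi,\qquad h=U-q+\frac{P_*}s,\qquad K=\frac vz,\qquad \theta=\log(\rho z).
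\end{equation}
Of these quantities, only $\theta$ depends on $x'$. We shall also need the time-independent function
\begin{equation}\label{k}
k(\xi)=\sup\big\{|\theta(0,x)|:\ |\xi(0,x_1)-\xi|\le1\big\}.
\end{equation}

\begin{lemma}\label{lem-z}
The function $z$ exists on $[0,T]$ and is of class $C^1$. The functions $z,1/z,q,h$ are bounded, and
\[
z-\bar V\in C^1([0,T];H^1),\qquad v-\bar V,\ h-\bar P/s\in C^1([0,T];L^2).
\]
They satisfy
\begin{gather}
h_t=-\pi_\xi=\gamma\pi q,\qquad zK_t=j_\xi+v\big(R+\av p-\pi\big),\qquad K=\frac{\av{\rho e^{-\theta}}}{\varrho},\label{hK}\\
\dot\theta+b\theta=\zeta,\qquad b=\pi\,\frac{e^{\gamma\theta}-1}\theta>0,\qquad\zeta=-\widetilde G-R+\varrho(u_1-U)q .\label{theta}
\end{gather}
At $t=0$ we have $\theta\le0$ and $\|\log z\|_\infty\le C$. At that time the functions $\theta$, $k$, $q$, $z-\bar V$ and $h-\bar P/s$ are bounded by $C$ in $L^2\cap L^\infty$.
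\end{lemma}
\begin{proof}
The initial bounds follow from \eqref{data}, since $\sum d_n^2\le C$ and $\xi(0,\cdot)$ is bi-Lipschitz with constant $C$.

Equation \eqref{z} is the linear equation $(z^\gamma)_t+\gamma\Sigma z^\gamma=\gamma$, and $\Sigma-\bar P\in C([0,T];H^1)$. This gives existence, positivity and the $H^1$ regularity of $z$. Subtracting $q_t=(\pi-\Sigma)_\xi$ from $U_t=-\Sigma_\xi$ gives
\begin{equation}\label{h-ode}
h_t=-\pi_\xi=\gamma\pi\,(U+P_*/s-h).
\end{equation}
Thus $h$ and $q$ are bounded and continuous.

Next, \eqref{mean} and \eqref{z} give
\[
v_t=j_\xi+v\,\partial_1\av{u_1}=j_\xi+v\big(R+\av p-\pi\big)+Kz_t ,
\]
which is the equation for $K$. The formula for $K$ holds because $\rho e^{-\theta}=1/z$.

Along a particle path, $\dot\xi=\varrho(u_1-U)$. Hence $(\log z)^{\cdot}=\pi-\Sigma+\varrho(u_1-U)q$. Adding $(\log\rho)^\cdot=-G-p$ and using $p-\pi=b\theta$, we obtain \eqref{theta}.
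\end{proof}

\subsection{Construction of weight function and comparison wave}
We call $\tau:\R\to[\tau_-,\tau_+]$ \emph{admissible} if it is locally absolutely continuous and nondecreasing, with limits $\tau_\pm$ at $\pm\infty$. For an admissible $\tau$ we write
\[
w=\tau_\xi,\qquad y=e^{-\tau},\qquad V=e^{\tau/\gamma},\qquad a=h-\frac ys,\qquad f=\frac\pi y .
\]
Thus $y$ is a comparison pressure, $V$ is the corresponding volume, and $\int w\,d\xi=\tau_+-\tau_-$. A \emph{center} of $\tau$ is a point $Y$ at which $\tau(Y)=\frac12(\tau_-+\tau_+)$.

Let $\Lambda\ge1$ be a constant, to be fixed in Lemma \ref{lem-J}. Adapting \cite{MY}, we define
\begin{equation}\label{J}
\cJ(t,\tau)=\int\frac1y\Big(\frac{a^2}2+KQ(z|V)+\Lambda k^2\Big)d\xi+\frac1{\gamma s}\int L(w,F(\tau))\,d\xi,\qquad J(t)=\inf_\tau\cJ(t,\tau).
\end{equation}
Here
\begin{equation}\label{L}
L(w,F)=w\log\frac wF-w+F=\sup_{\ell\in\R}\big\{\ell w-(e^\ell-1)F\big\}\ge0 ,
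\end{equation}
and the supremum is the definition when $w$ or $F$ vanishes.

\begin{lemma}\label{lem-min}
\begin{enumerate}
\item If $Y$ is a center of an admissible $\tau$, then
\begin{equation}\label{coer}
\|\tau-\bar\tau(\cdot-Y)\|_{L^1}+\|h-\bar P(\cdot-Y)/s\|_{L^2}^2\le C\big(1+\cJ(t,\tau)\big).
\end{equation}
\item The infimum $J(t)$ is attained, and minimizers can be chosen Borel measurably in $t$. The function $J$ is Lipschitz. For almost every $t$, we have $J'(t)=\partial_t\cJ(t,\tau)$ for every minimizer $\tau$ at time $t$.
\item For a minimizer, $w$ is Lipschitz, $w_\xi\in L^1$, $w(\pm\infty)=0$, and
\begin{equation}\label{EL}
\big(w-F(\tau)\big)_\xi=\gamma s\,wZ,\qquad Z=\frac{a^2}{2y}+\frac as+\frac{KV(f^\beta-1)}{\gamma-1}+\frac{\Lambda k^2}y .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Taking $\ell=-\log2$ in \eqref{L} gives $F\le2L+2w\log2$. Hence $\int F(\tau)\,d\xi\le C(1+\cJ)$. By Lemma \ref{lem-profile}, this bounds the $L^1$ distance from $\tau$ to the step function with values $\tau_\pm$ and jump at $Y$. The function $\bar\tau(\cdot-Y)$ lies within $L^1$ distance $C$ of the same step. Since $\|a\|_{L^2}^2\le C\cJ$, we obtain \eqref{coer}.

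(2) We have $\cJ(t,\bar\tau)<\infty$. Along a minimizing sequence the centers are bounded, by \eqref{coer} and the fact that $h-\bar P/s\in L^2$. Taking $\ell$ large in \eqref{L} shows that the derivatives $w$ are equi-integrable. A subsequence therefore converges locally uniformly, and its derivatives converge weakly in $L^1_{\rm loc}$. The limit is admissible by \eqref{coer}. The first integral in \eqref{J} is lower semicontinuous by Fatou's lemma. The second is lower semicontinuous by \eqref{L}, applied with bounded compactly supported functions $\ell(\xi)$. Thus the limit is a minimizer.

By Lemma \ref{lem-z}, $\cJ(\cdot,\tau)$ is $C^1$ whenever it is finite. Moreover, $|\partial_t\cJ|$ is at most $\cJ^{1/2}$ times a constant that depends on the solution but not on $\tau$. Hence $\sqrt J$ is Lipschitz. If $\tau$ is a minimizer at time $t$, then $\cJ(\cdot,\tau)$ touches $J$ from above at $t$. This gives the formula for $J'$.

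If $t_n\to t$, minimizers at the times $t_n$ form a minimizing sequence at time $t$. The set of minimizers is therefore compact in the topology of locally uniform convergence, and upper semicontinuous in $t$. It has a Borel selection by \cite{KR}.

(3) Since $Q(V)+yV=\gamma Q(V)$ and $Q(V)=yV/(\gamma-1)$, the first integrand in \eqref{J} equals
\begin{equation}\label{expand}
\frac1y\Big(\frac{h^2}2+KQ(z)+\Lambda k^2\Big)-\frac hs+v+\frac y{2s^2}-\frac{\gamma KV}{\gamma-1}.
\end{equation}
Its derivative with respect to $\tau$ is $Z$, which is bounded. For $\varphi\in C_c^\infty(\R)$ and small $\eta$, define an admissible $\tau^\eta$ by $\tau^\eta(\xi+\eta\varphi(\xi))=\tau(\xi)$. Then $(\tau^\eta-\tau)/\eta\to-\varphi w$ in $L^1$. The second integral in \eqref{J} changes by
\[
\int\big(\eta F(\tau)\varphi_\xi-w\log(1+\eta\varphi_\xi)\big)d\xi .
\]
Differentiating at $\eta=0$ gives \eqref{EL} in the sense of distributions. Thus $w_\xi=w(\gamma sZ+F'(\tau))$, with a bounded coefficient. The remaining claims follow because $w\in L^1$.
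\end{proof}

\section{Local existence and a priori estimates}

\subsection{Local existence}
The following proposition is obtained by the standard iteration scheme for strong solutions; see \cite{CCK}. The profile contributes only smooth coefficients with exponentially decaying derivatives.

\begin{proposition}\label{local}
Let $\inf\rho_0>0$, $\rho_0-\bar\rho\in H^1\cap W^{1,6}$ and $u_0-\bar ue_1\in H^2$. Then \eqref{ns} has a unique strong solution on some interval $[0,t_1]$. For fixed $\eps$, the time $t_1$ is bounded from below in terms of $\inf\rho_0$ and these norms.
\end{proposition}

With $E(t)$ as in \eqref{bounds}, define the continuous function
\[
\cN(t)=\max\big\{\|\rho\|_\infty,\ \|1/\rho\|_\infty,\ \|z\|_\infty,\ \|1/z\|_\infty,\ E(t)\big\}.
\]
By \eqref{data} and Lemma \ref{lem-z}, $\cN(0)\le C$. The main estimate is the following.

\begin{proposition}\label{apriori}
There is a constant $C_*$, depending only on $\gamma,\mu,\rho_\pm$ and $M$, with the following property. For every $N\ge1$ there is $\eps_1(N,M)>0$ such that, if $\eps\le\eps_1$ and a strong solution with data \eqref{data} satisfies
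\begin{equation}\label{boot}
\cN(t)\le N\qquad(0\le t\le T),
\end{equation}
then $\cN(t)\le C_*$ on $[0,T]$.
\end{proposition}

In the rest of this section we assume \eqref{boot}. The words ``$\eps$ small'' mean $\eps\le\eps_1(N,M)$, and all time intervals are intersected with $[0,T]$.

\subsection{Estimates of the velocity}
Put $A=1+\|\nabla u\|^2$ and $W=1+\|\dot u\|^2$.

\begin{lemma}\label{lem-hoff}
Let $\eps$ be small. For an integer $n\ge0$, put $I=[n,n+2]$ and $\sigma=t-n+\eps^2$. Then
\begin{gather}
\sup_I\big(\sigma A+(t-n)\sigma W\big)+\int_I\big(A+\sigma W+(t-n)\sigma\|\nabla\dot u\|^2\big)dt\le C_N,\label{hoff}\\
\int_I\|\widetilde u\|_\infty^2\,dt\le C_N\eps,\qquad\int_I\|u\|_\infty^2\,dt\le C_N .\label{usup}
\end{gather}
For $t\ge1$ we have
\begin{equation}\label{late}
A+W+\|u\|_\infty+\|\nabla u\|_6+\|\Sigma\|_\infty+\int_t^{t+1}\|\nabla\dot u\|^2\,dt'\le C_N .
\end{equation}
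\end{lemma}
\begin{proof}
We argue by induction on $n$, assuming that $\eps^2A(n)\le1+M^2$. This holds for $n=0$. For small $\eps$ it passes from $n$ to $n+1$ by \eqref{hoff}, so the constants do not accumulate.

\smallskip\noindent\textit{Step 1. Energy.} Translate the profile so that its distance from $(\rho,u)(n)$ is at most $2N$. Keep this translate fixed on $I$, and put $\bar p=\bar\rho^\gamma$ and $\psi=u-\bar ue_1$. With $p(\rho|\bar\rho)=p-\bar p-\gamma\bar\rho^{\gamma-1}(\rho-\bar\rho)$, the relative energy identity is
\begin{multline}\label{energy}
\frac d{dt}\int\Big(\frac\rho2|\psi|^2+\frac{p(\rho|\bar\rho)}{\gamma-1}\Big)dx+\mu\|\nabla\psi\|^2+(\mu+\lambda)\|\dv\psi\|^2\\
=-\int\partial_1\bar u\,\big(\rho\psi_1^2+p(\rho|\bar\rho)\big)dx-\int\partial_1^2\bar u\,\Big(\frac\rho{\bar\rho}-1\Big)\psi_1\,dx .
\end{multline}
Gronwall's inequality gives $\sup_I\|(\rho-\bar\rho,\psi)\|+\int_IA\,dt\le C_N$.

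The functions $G+\bar p$ and $\omega$ have $L^2$ norms at most $C_NA^{1/2}$. By \eqref{CZ}, their gradients have $L^2$ norms at most $C_NW^{1/2}$. The function $p-\bar p$ is bounded by $C_N$ in $L^2\cap L^\infty$. Since $\dv u=(G+\bar p)+(p-\bar p)$, \eqref{i3} and \eqref{CZ} yield
\begin{equation}\label{grad}
\|\nabla u\|_4^4\le C_N\big(A^{3/2}W^{1/2}+\eps^2A^{1/2}W^{3/2}\big),\qquad\|\nabla u\|_6^2\le C_N\big(A^{2/3}W^{1/3}+\eps^{4/3}W\big).
\end{equation}

\smallskip\noindent\textit{Step 2. The gradient.} Following \cite{Ho}, multiply the momentum equation by $\dot u$. The viscous terms produce a time derivative and terms bounded by $C\|\nabla u\|_3^3$. For the pressure term we use
\[
-\int\nabla p\cdot\dot u\,dx=\int(p-\bar p)\dv\dot u\,dx-\int\partial_1\bar p\,\dot u_1\,dx,
\]
together with $\dv\dot u=(\dv u)^\cdot+\partial_iu_l\partial_lu_i$ and $(p-\bar p)^\cdot=-\gamma p\dv u-u_1\partial_1\bar p$. Define
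\[
A_1=\frac\mu2\|\nabla u\|^2+\frac{\mu+\lambda}2\|\dv u\|^2-\int(p-\bar p)\dv u\,dx+C_N,
\]
with the constant so large that $cA\le A_1\le C_NA$. We obtain
\[
A_1'+c_NW\le C_N\big(A+\|\nabla u\|_3^3\big).
\]
By \eqref{grad},
\[
\|\nabla u\|_3^3\le\|\nabla u\|\|\nabla u\|_4^2\le C_N\big(A^{5/4}W^{1/4}+\eps A^{3/4}W^{3/4}\big).
\]
Young's inequality then gives $A_1'+c_NW\le C_NA^2(1+\eps^4A)$. As long as $\eps^4A\le1$, it follows that
\[
(\sigma A_1)'+c_N\sigma W\le C_NA\,\sigma A_1+A_1 .
\]
Hence $\sigma A+\int_n^t\sigma W\le C_N$. In particular $\eps^4A\le C_N\eps^2<1$, so the bound holds on all of $I$. It also gives $\int_IW\,dt\le C_N\eps^{-2}$.

\smallskip\noindent\textit{Step 3. The acceleration.} Apply $\partial_t+\dv(u\,\cdot)$ to the momentum equation. As in \cite{Ho}, this gives
\[
\rho(\dot u)^\cdot-\mu\Delta\dot u-(\mu+\lambda)\nabla\dv\dot u=\dv\mathsf M,\qquad|\mathsf M|\le C\big(|\nabla u|^2+p|\nabla u|\big).
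\]
Testing with $\dot u$ and using \eqref{grad}, we find
\[
\frac d{dt}\int\rho|\dot u|^2dx+\mu\|\nabla\dot u\|^2\le C_N\big(A+\eps^2(AW)^{1/2}\big)W+C_NA^2 .
\]
By Steps 1 and 2, the coefficient of $W$ has integral at most $C_N$ over $I$. Multiply by $(t-n)\sigma$. The derivative of this weight is at most $2\sigma$, and $(t-n)\sigma A^2\le C_N$. Gronwall's inequality completes the proof of \eqref{hoff}.

\smallskip\noindent\textit{Step 4. Pointwise bounds.} By \eqref{grad}, $\int_I\|\nabla u\|_6^2\,dt\le C_N\eps^{-2/3}$. With \eqref{i2}, this gives the first bound in \eqref{usup}. The second follows because $\|\av u\|_\infty^2\le C_NA^{1/2}$ by \eqref{i1}. For \eqref{late}, use \eqref{hoff} at times $t\ge n+1$, together with \eqref{grad}, \eqref{i2} and $\|\av{G+\bar p}\|_\infty^2\le C_N(AW)^{1/2}$.
\end{proof}

\subsection{Decay of the transverse part}

\begin{lemma}\label{lem-trans}
For small $\eps$ and every integer $n\ge0$,
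\begin{equation}\label{forcing}
\int_n^{n+1}\big(\|\zeta\|+\|\zeta\|_\infty+\|\widetilde u\|+\|\widetilde u\|^2+\|\widetilde u\|_\infty\big)dt\le C_N\eps^{1/2}e^{-c_Nn}.
\end{equation}
For $t\ge1$,
\begin{equation}\label{udecay}
\|\widetilde u\|+\|\widetilde u\|_\infty\le C_N\eps^{1/2}e^{-c_Nt}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{h-ode}, \eqref{boot} and \eqref{usup}, we have $\|h\|_\infty\le C_N$. Hence $\|q\|_\infty\le C_N(1+\|u\|_\infty)$, and
\begin{equation}\label{zeta}
\|\zeta+\widetilde G\|_r\le C_N(1+\|u\|_\infty)\|\widetilde u\|_r\qquad(r=2,\infty).
\end{equation}
Also $c_N\le b\le C_N$ and $\|\widetilde\rho\|+\|\widetilde p\|\le C_N\|\theta\|$. The last bound holds because $\rho=e^\theta/z$ and $z$ is independent of $x'$.

\smallskip\noindent\textit{Step 1. The initial layer.} Let $n=0$ and $\sigma=t+\eps^2$. The terms involving $\widetilde u$ in \eqref{forcing} and \eqref{zeta} are controlled by \eqref{usup} and by $\|\widetilde u\|^2\le C\eps^2A$. Next, \eqref{i1}, \eqref{CZ} and \eqref{hoff} give
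\[
\int_0^1\|\widetilde G\|\,dt\le C_N\eps\int_0^1W^{1/2}dt\le C_N\eps\Big(\int_0^1\frac{dt}\sigma\Big)^{1/2}\le C_N\eps^{1/2}.
\]
By \eqref{i3},
\[
\|\dot u\|_4\le C\big(\sigma\|\dot u\|^2+t\sigma\|\nabla\dot u\|^2\big)^{1/2}\,\sigma^{-1/2}\big(t^{-1/8}+\eps^{1/2}t^{-3/8}\big).
\]
Since $\int_0^1\sigma^{-1}(t^{-1/4}+\eps t^{-3/4})\,dt\le C\eps^{-1/2}$, we get $\int_0^1\|\dot u\|_4\,dt\le C_N\eps^{-1/4}$. Thus \eqref{i2} and \eqref{CZ} give $\int_0^1\|\widetilde G\|_\infty\,dt\le C_N\eps^{1/2}$. This proves \eqref{forcing} for $n=0$. By \eqref{theta}, it also gives $\|\theta(1)\|\le C_N$.

\smallskip\noindent\textit{Step 2. Exponential decay in $L^2$.} Let $t\ge1$, and put $\alpha(t)=1+\|\av{\dot u}\|_\infty$. By \eqref{i1} and \eqref{late}, $\int_t^{t+1}\alpha^2\le C_N$. We have
\begin{equation}\label{meanacc}
\av u^\cdot=\av{\dot u}+S,\qquad S=\widetilde u_1\partial_1\av u-\av{\widetilde u\cdot\nabla u},\qquad\|S\|\le C\|\widetilde u\|_3\|\nabla u\|_6\le C_N\eps^{5/6}\|\nabla\widetilde u\| .
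\end{equation}
Testing the momentum equation with $\widetilde u$ gives
\[
\frac12\frac d{dt}\int\rho|\widetilde u|^2dx+\mu\|\nabla\widetilde u\|^2+(\mu+\lambda)\|\dv\widetilde u\|^2=\int\big(\widetilde p\dv\widetilde u-\widetilde\rho\av{\dot u}\cdot\widetilde u-\rho S\cdot\widetilde u\big)dx .
\]
For small $\eps$ we deduce
\begin{equation}\label{ut}
\frac d{dt}\int\rho|\widetilde u|^2dx+\mu\|\nabla\widetilde u\|^2\le C_N\alpha^2\|\theta\|^2 .
\end{equation}

Put $\Phi=\cT(\rho\widetilde u)$, so that $\|\Phi\|\le C_N\eps\|\widetilde u\|$. We have $\widetilde G=\cT(\rho\dot u)$ and
\[
\rho\dot u=\partial_t(\rho\widetilde u)+\partial_i(\rho u_i\widetilde u)+\rho\av{\dot u}+\rho S .
\]
Therefore
\[
\widetilde G-\dot\Phi=-u\cdot\nabla\Phi+\cT\partial_i(\rho u_i\widetilde u)+\cT\big(\widetilde\rho\av{\dot u}+\rho S\big).
\]
The function $\Theta=\theta+\Phi$ satisfies $\dot\Theta+b\Theta=b\Phi+(\zeta+\widetilde G)+(\dot\Phi-\widetilde G)$. By \eqref{i1}, \eqref{i4} and \eqref{zeta}, the right side has $L^2$ norm at most $C_N\eps(\|\nabla\widetilde u\|+\alpha\|\theta\|)$. Hence
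\[
\frac d{dt}\int\rho\Theta^2dx+c_N\|\Theta\|^2\le C_N\eps^2\big(\|\nabla\widetilde u\|^2+\alpha^2\|\theta\|^2\big).
\]
Add $\eps$ times \eqref{ut}, and put $\mathcal L=\int\rho(\Theta^2+\eps|\widetilde u|^2)\,dx$. Since $\|\theta\|^2\le C_N\mathcal L$, we obtain
\[
\mathcal L'+c_N\mathcal L\le C_N\eps\,\alpha^2\mathcal L .
\]
For small $\eps$, this gives $\|\theta\|\le C_Ne^{-c_Nt}$. Returning to \eqref{ut} and using \eqref{i1}, we conclude that
\begin{equation}\label{L2decay}
\|\theta(t)\|^2+\|\widetilde u(t)\|^2+\int_t^{t+1}\big(\|\nabla\widetilde u\|^2+\|\widetilde G\|^2\big)dt'\le C_Ne^{-c_Nt}.
\end{equation}

\smallskip\noindent\textit{Step 3. Interpolation.} For $t\ge1$, \eqref{i1} and \eqref{late} give $\|\widetilde u\|+\|\widetilde G\|\le C_N\eps$. Taking geometric means with \eqref{L2decay} gives the required $L^2$ bounds. For the $L^\infty$ bounds, \eqref{i2}, \eqref{i3} and \eqref{CZ} give
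\[
\|\widetilde u\|_\infty\le C_N\eps^{1/2}\|\widetilde u\|^{1/4},\qquad\|\widetilde G\|_\infty\le C_N\eps^{1/2}\|\widetilde G\|^{1/4}\big(\|\dot u\|+\|\nabla\dot u\|\big)^{3/4}.
\]
Now \eqref{forcing} and \eqref{udecay} follow from \eqref{late}, \eqref{zeta} and \eqref{L2decay}.
\end{proof}

We split $\theta=\theta^0+\theta^1$ by solving along particle paths
\[
\dot\theta^0+b\theta^0=0,\quad\theta^0|_{t=0}=\theta|_{t=0},\qquad\qquad\dot\theta^1+b\theta^1=\zeta,\quad\theta^1|_{t=0}=0 .
\]
The part $\theta^0$ is large but has a sign, while $\theta^1$ is small.

\begin{lemma}\label{lem-split}
For small $\eps$,
\begin{equation}\label{split}
-k(\xi)\le\theta^0\le0,\qquad\kappa(t):=\|\theta^1\|+\|\theta^1\|_\infty\le C_N\eps^{1/2}e^{-c_Nt}.
\end{equation}
With constants independent of $N$,
\begin{equation}\label{Kbound}
|\theta|\le C,\qquad\int\rho\theta^2dx\le C,\qquad c\pi\le b\le C\pi,\qquad\tfrac12\le K\le C,\qquad-\kappa\le K-1\le C(k+\kappa).
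\end{equation}
\end{lemma}
\begin{proof}
The bound on $\kappa$ follows from \eqref{forcing} and $b\ge c_N$. Along each path, $\theta^0$ stays nonpositive and $|\theta^0|$ is nonincreasing. By \eqref{forcing}, the mass coordinate of a particle changes by at most
\[
\int_0^T\|\varrho(u_1-U)\|_\infty\,dt\le C_N\eps^{1/2}\le1 .
\]
Hence $|\theta^0|\le k$ by \eqref{k}. Conservation of mass gives $\int\rho|\theta^0|^2dx\le C$. Finally, \eqref{hK} gives $e^{-\kappa}\le K\le e^{k+\kappa}$. These facts imply \eqref{Kbound} for small $\eps$.
\end{proof}

\subsection{Relative entropy method}
From now on, $\tau$ is the measurable family of minimizers given by Lemma \ref{lem-min}. Define
\[
B(f)=\frac{f(f^\beta-1)}{\gamma-1}-\frac{f-1}\gamma,\qquad\Gamma(f)=\frac\gamma{\gamma-1}\big(f-f^{1/\gamma}\big).
\]
Then $B(1)=B'(1)=0$ and $B''(f)=(1+\beta)f^{\beta-1}/\gamma$. In particular,
\begin{equation}\label{B}
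B(f)\ge\frac{(1-f)_+^2}{2\gamma},\qquad f\le C(1+B(f)).
\end{equation}

\begin{lemma}\label{lem-id}
For almost every $t$,
\begin{equation}\label{identity}
\begin{aligned}
J'={}&-\frac1\gamma\int\frac{f_\xi^2}f\,d\xi-s\int w\Big[\frac{f(a^2+2\Lambda k^2)}{2y}+VB(f)\Big]d\xi\\
&-\frac s{\gamma-1}\int wV(K-1)f(f^\beta-1)\,d\xi+\int\Gamma(f)\,zK_t\,d\xi .
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Keep $\tau$ fixed. Since $Kz_t=v_t-zK_t$, we have
\[
\partial_t\big(KQ(z|V)\big)=(y-\pi)v_t+\gamma\big(Q(z)-Q(V)\big)K_t .
\]
Also $\gamma(Q(z)-Q(V))/y=\Gamma(f)z$. By Lemma \ref{lem-min}, \eqref{mean} and \eqref{hK},
\[
J'=\int\Big(-\frac ay\pi_\xi+(1-f)U_\xi\Big)d\xi+\int\Gamma(f)zK_t\,d\xi .
\]
Now use
\[
\pi_\xi=y(f_\xi-fw),\qquad q=\frac1\gamma\Big(w-\frac{f_\xi}f\Big),\qquad U=(a+q)+\frac{y-P_*}s .
\]
Both $f-1$ and $a+q$ belong to $H^1$. Integrating by parts, the first integral in $J'$ becomes
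\[
\int w\Big(af+\frac{(f-1)y}s\Big)d\xi-\frac1\gamma\int\frac{f_\xi^2}f\,d\xi-\frac1\gamma\int w_\xi f\,d\xi .
\]
By \eqref{F} and \eqref{EL}, we have $F'(\tau)/\gamma=y/s-sV/\gamma$ and $w_\xi/\gamma=w\big(sZ+F'(\tau)/\gamma\big)$. The total coefficient of $w$ is therefore
\begin{multline*}
af+\frac{(f-1)y}s-f\Big(sZ+\frac ys-\frac{sV}\gamma\Big)\\
=-\frac{sf(a^2+2\Lambda k^2)}{2y}-sVB(f)-\frac{sV(K-1)f(f^\beta-1)}{\gamma-1}-\frac{F'(\tau)}\gamma .
\end{multline*}
The last term does not contribute, because $\int wF'(\tau)\,d\xi=F(\tau_+)-F(\tau_-)=0$.
\end{proof}

We define the dissipation
\[
\cD(t)=\int\frac{f_\xi^2}f\,d\xi+\int w\big(fa^2+fk^2+B(f)\big)d\xi .
\]
The next lemma is the heart of the proof. Its constants do not depend on $N$.

\begin{lemma}\label{lem-J}
The constant $\Lambda$ can be chosen independently of $N$ so that, for small $\eps$,
\begin{equation}\label{Jbound}
\sup_{[0,T]}J+\int_0^T\cD\,dt\le C .
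\end{equation}
\end{lemma}
\begin{proof}
Put $g=(1-f)_+\in[0,1]$. We have $Q(z|V)\ge cg^2$ and $K\ge\frac12$. Hence
\begin{equation}\label{g}
\int\rho g^2dx=\int g^2d\xi\le CJ .
\end{equation}
By \eqref{boot}, we also have $c_N\le f\le C_N$ and $\|\Gamma(f)\|^2\le C_NJ$.

\smallskip\noindent\textit{Step 1. The term containing $K-1$.} For $f\le1$ we have $0\le1-f^\beta\le g$. Thus \eqref{Kbound} and \eqref{B} give, for all values of $f$,
\[
-\frac{(K-1)f(f^\beta-1)}{\gamma-1}\le Ckfg+C_N\kappa\le\frac12B(f)+Cfk^2+C_N\kappa .
\]
We fix $\Lambda$ so large that the term $Cfk^2$ is absorbed by half of the $\Lambda$ term in \eqref{identity}. Since $\int w\,d\xi=\tau_+-\tau_-$, the remaining error is at most $C_N\kappa$.

\smallskip\noindent\textit{Step 2. The term containing $K_t$.} By \eqref{hK} and $p-\pi=b\theta$,
\[
\int\Gamma(f)zK_t\,d\xi=-\int\Gamma'(f)f_\xi\,j\,d\xi+\int\Gamma(f)\big(R+b\theta^1+b\theta^0\big)dx .
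\]
The terms containing $j$, $R$ and $\theta^1$ are together at most
\[
\frac1{2\gamma}\int\frac{f_\xi^2}f\,d\xi+C_N\big(\|\widetilde u\|^2+\kappa J^{1/2}\big).
\]
Since $\theta^0\le0$, the last term is positive only where $f<1$. There, using $1/\rho=Vf^{-1/\gamma}e^{-\theta}$, we get
\[
-\frac{\Gamma(f)}\rho=\frac\gamma{\gamma-1}Ve^{-\theta}(1-f^\beta)\le Cg .
\]
Combining these estimates with Step 1 gives
\begin{equation}\label{Jdiff}
J'+c\cD\le C\int\rho\,g\,b\,|\theta^0|\,dx+C_N\big(\kappa(1+J^{1/2})+\|\widetilde u\|^2\big).
\end{equation}

\smallskip\noindent\textit{Step 3. An estimate along particle paths.} Fix a particle path, and let $d(t)=|\theta^0|$ along it, so that $d'=-bd$. We have $c\pi\le b\le C\pi$ and $\pi=yf$. Hence there is $c_1>0$, independent of $N$, such that
\[
b\ge2c_1(1-g),\qquad bg\le Cg .
\]
We claim that
\begin{equation}\label{path}
\int_0^Tgbd\,dt\le C\,d(0)\int_0^Te^{-c_1t}g\,dt .
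\end{equation}
Let $t_*$ be the first time $t$ at which $\int_0^tg=(1+t)/2$, and let $t_*=T$ if there is no such time. For $t\le t_*$,
\[
d(t)\le d(0)\exp\Big(-2c_1\int_0^t(1-g)\Big)\le e^{c_1}d(0)\,e^{-c_1t}.
\]
This proves the required bound for the integral over $[0,t_*]$. If $t_*<T$, then $\int_0^{t_*}g\ge\frac12$, and
\[
\int_{t_*}^Tgbd\,dt\le\int_{t_*}^T(-d')\,dt\le e^{c_1}d(0)\,e^{-c_1t_*}\le2e^{c_1}d(0)\int_0^{t_*}e^{-c_1t}g\,dt .
\]
This proves \eqref{path}.

The flow carries $\rho_0\,dx$ to $\rho\,dx$. Integrate \eqref{path} over all particles, and use the Cauchy--Schwarz inequality and \eqref{g}. We obtain
\[
\int_0^T\!\!\int\rho\,g\,b\,|\theta^0|\,dx\,dt\le C\|\sqrt{\rho_0}\,\theta(0)\|\int_0^Te^{-c_1t}J^{1/2}dt\le C\sup_{[0,T]}J^{1/2}.
\]

\smallskip\noindent\textit{Step 4. Conclusion.} By Lemma \ref{lem-z}, $J(0)\le\cJ(0,\bar\tau)\le C$. Integrating \eqref{Jdiff} and using \eqref{forcing} and \eqref{split}, we find
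\[
\sup_{[0,T]}J+\int_0^T\cD\,dt\le\big(C+C_N\eps^{1/2}\big)\Big(1+\sup_{[0,T]}J^{1/2}\Big).
\]
This gives \eqref{Jbound} once $C_N\eps^{1/2}\le1$.
\end{proof}

\subsection{Uniform bounds for the density}
The functional $J$ controls $h$, but it does not control $U$ and $q$ separately. We recover them from the physical kinetic energy.

\begin{lemma}\label{lem-kin}
For small $\eps$,
\begin{equation}\label{kin}
\sup_{[0,T]}\Big(\int q^2d\xi+\int\rho|u-Ue_1|^2dx\Big)+\int_1^T\|\partial_1\av{u'}\|^2dt\le C .
\end{equation}
\end{lemma}
\begin{proof}
We shall use the following consequences of \eqref{Jbound} and of the form of $Q$:
\begin{equation}\label{Qf}
\int\big(a^2+Q(z|V)\big)d\xi\le C,\qquad z+|\log z|\le C\big(1+Q(z|V)\big).
\end{equation}

\smallskip\noindent\textit{Step 1. Consequences of the dissipation.} By \eqref{EL} and \eqref{Kbound}, $Z\ge-C$. Hence $w_\xi\ge-Cw$, and
\[
w(\xi)\le C\int_\xi^{\xi+1}w\le C .
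\]
Since $\gamma q=w-f_\xi/f$, it follows from \eqref{B} that
\begin{equation}\label{piq}
\int\pi q^2d\xi\le C(1+\cD).
\end{equation}
On the set $\{f\ge2\}$ we have $f^\beta\le CQ(z|V)$. As $f\to1$ at infinity,
\[
\|f\|_\infty^{(1+\beta)/2}\le C+C\int_{\{f\ge2\}}f^{\beta/2}\frac{|f_\xi|}{\sqrt f}\,d\xi\le C(1+\cD^{1/2}).
\]
Using \eqref{Kbound} and $\pi^2z=\pi^{1+\beta}$, we obtain
\begin{equation}\label{ppi}
\|p-\pi\|^2\le C\|\pi\|_\infty^{1+\beta}\int\rho\theta^2dx\le C(1+\cD).
\end{equation}

Put $D=\mu\|\nabla u\|^2+(\mu+\lambda)\|\dv u\|^2$. We claim that
\begin{equation}\label{qD}
\int q^2d\xi\le C(1+\cD+D)+C_N\|\widetilde u\|^2 .
\end{equation}
The set $\mathcal S=\{f<\frac12\}$ has measure $|\mathcal S|\le C$ by \eqref{g}. Outside $\mathcal S$, the bound follows from \eqref{piq}. To treat $\mathcal S$, note that
\begin{equation}\label{uq}
\av{u_1}=q+a-j+(y-P_*)/s .
\end{equation}
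Consider any $\xi$-interval of length $|\mathcal S|+1$. Its complement of $\mathcal S$ has measure at least one, so by \eqref{uq} it contains a point at which
\[
\av{u_1}^2\le C(1+\cD)+C_N\|\widetilde u\|^2 .
\]
The length of this interval in the variable $x_1$ is $\int Kz\,d\xi\le C$, by \eqref{Qf}. Hence $\av{u_1}$ oscillates on it by at most $CD^{1/2}$. It follows that $\|\av{u_1}\|_\infty^2$ is bounded by the right side of \eqref{qD}. Using \eqref{uq} again, now on $\mathcal S$, proves the claim.

\smallskip\noindent\textit{Step 2. An energy without a shift.} Let $h^\sharp(\xi)$ be a Lipschitz function with $h^\sharp_\xi\in L^1$ and $h-h^\sharp\in L^2$. Define
\[
\cA=\frac12\int\rho|u-Ue_1|^2dx+\int\Big(\frac{q^2}2+(h-h^\sharp)q-h^\sharp_\xi\log z\Big)d\xi .
\]
Since $q=(\log z)_\xi$, an integration by parts shows that $\cA$ does not depend on $h^\sharp$. Take $h^\sharp=y/s$, and use \eqref{Qf} and $w\le C$. This gives
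\begin{equation}\label{Aeq}
\frac14\Big(\int q^2d\xi+\int\rho|u-Ue_1|^2dx\Big)-C\le\cA\le\int q^2d\xi+\int\rho|u-Ue_1|^2dx+C .
\end{equation}
In particular, $\cA(0)\le C$.

To differentiate $\cA$, take instead $h^\sharp=\bar P/s$, and put $u^\sharp=h^\sharp-P_*/s$. Then $U-u^\sharp=q+h-h^\sharp$, so that
\[
\cA=\frac12\int\rho|u-u^\sharp e_1|^2dx-\frac12\int(h-h^\sharp)^2d\xi-\int h^\sharp_\xi\log z\,d\xi .
\]
We have $(u^\sharp)^\cdot=(u_1-U)\partial_1u^\sharp$. Write $p=\pi+(p-\pi)$ in the momentum equation. The derivative of the first term of $\cA$ is then
\[
-D+\int(p-\pi)\dv u\,dx-\int\pi_\xi\big(\av{u_1}-u^\sharp\big)d\xi+\int\partial_1u^\sharp\big(\partial_1\av{u_1}-\av p+\pi-R\big)dx .
\]
By \eqref{mean} and \eqref{z}, the last integral equals $\int h^\sharp_\xi(\log z)_t\,d\xi$. It cancels the derivative of the third term of $\cA$. The second term has derivative $\int(h-h^\sharp)\pi_\xi\,d\xi$. Therefore
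\[
\cA'=-D+\int(p-\pi)\dv u\,dx+\gamma\int\pi q(q-j)\,d\xi .
\]
By \eqref{piq} and \eqref{ppi},
\begin{equation}\label{A1}
\cA'+\tfrac12D\le C(1+\cD)+C_N\|\widetilde u\|^2 .
\end{equation}
Put $\cK=\int\rho|u'|^2dx$. Combining \eqref{A1} with \eqref{qD} and \eqref{Aeq}, we obtain
\begin{equation}\label{A2}
\cA'+c\cA\le C(1+\cD+\cK)+C_N\|\widetilde u\|^2 .
\end{equation}

\smallskip\noindent\textit{Step 3. The transverse kinetic energy.} Integrating \eqref{A1} and using \eqref{Jbound}, \eqref{forcing} and \eqref{Aeq}, we get $\cK\le C$ on $[0,1]$. For $t\ge1$, test the transverse momentum equations with $\av{u'}$. This gives
\[
\frac d{dt}\Big(\cK-\int\rho|\widetilde u'|^2dx\Big)+2\mu\|\partial_1\av{u'}\|^2=2\int\rho\,\widetilde u'\cdot\av{u'}^\cdot\,dx\le C_N\|\widetilde u\| ,
\]
where we used \eqref{meanacc} and \eqref{late}. By \eqref{udecay}, for small $\eps$,
\[
\sup_{[0,T]}\cK+\int_1^T\|\partial_1\av{u'}\|^2dt\le C .
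\]
Now \eqref{A2}, \eqref{Jbound} and \eqref{forcing} give $\cA\le C$ on $[0,T]$. The lemma follows from \eqref{Aeq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
By \eqref{Qf}, every $\xi$-interval of unit length contains a point at which $|\log z|\le C$. By \eqref{kin}, $(\log z)_\xi=q$ is bounded in $L^2$. Hence $|\log z|\le C$ everywhere. Since $\rho=e^\theta/z$, \eqref{Kbound} gives $|\log\rho|\le C$.

It remains to bound $E$. We now have $\|z-V\|_{L^2}\le C$, and $U=a+q+(y-P_*)/s$ with $(p_\pm-P_*)/s=u_\pm$. By \eqref{coer}, \eqref{Qf} and \eqref{kin}, the pair $(1/z,U)$ is within $L^2$ distance $C$ of the step with values $(\rho_\pm,u_\pm)$ and jump at a center of $\tau$. The measures $d\xi$ and $dx_1$ are comparable, and $\|\theta\|+\|u-Ue_1\|\le C$. Thus $(\rho,u)$ is within distance $C$ of a planar step, and hence of a translate of the profile. None of these constants depends on $N$.
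\end{proof}

\subsection{Higher order estimates}
In this subsection only, the constants may depend on $\eps$, on $T_{\max}$ and on the solution.

\begin{lemma}\label{lem-high}
Let $\eps$ be small, and suppose that a strong solution satisfies $\cN\le N$ on $[0,T_{\max})$ with $T_{\max}<\infty$. Then $\rho-\bar\rho$ stays bounded in $H^1\cap W^{1,6}$, and $u-\bar ue_1$ stays bounded in $H^2$.
\end{lemma}
\begin{proof}
By \eqref{energy} and Lemma \ref{lem-hoff}, on $[T_{\max}/2,T_{\max})$ the quantities $\|(\rho-\bar\rho,u-\bar ue_1)\|$, $A$, $W$ and $\|\nabla u\|_6$ are bounded. On the same interval, $\|\dot u\|_{H^1}$ is square integrable in time.

Differentiate the continuity equation, and use $\nabla\dv u=\nabla G+\nabla p$ and \eqref{CZ}. For $r=2,6$ we obtain
\[
\frac d{dt}\|\nabla\rho\|_r\le C(1+\|\nabla u\|_\infty)\|\nabla\rho\|_r+C\|\dot u\|_r,\qquad\|\nabla^2u\|_r\le C\big(\|\dot u\|_r+\|\nabla\rho\|_r\big).
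\]
We apply the logarithmic inequality of Beale--Kato--Majda type (see \cite{HLX}) to cut-offs of $u$ minus its local means. It gives
\[
\|\nabla u\|_\infty\le C\big(1+\|\dv u\|_\infty+\|\omega\|_\infty+\|\nabla u\|_6\big)\log\big(e+\|\nabla u\|_{W^{1,6}}\big).
\]
By \eqref{CZ} and Sobolev's inequality, the first factor is at most $C(1+\|\dot u\|_{H^1})$. Consequently
\[
\frac d{dt}\log\big(e+\|\nabla\rho\|_6\big)\le C\big(1+\|\dot u\|_{H^1}^2\big)\log\big(e+\|\nabla\rho\|_6\big).
\]
Thus $\|\nabla\rho\|_6$ is bounded, and $\|\nabla u\|_\infty$ is integrable in time. The case $r=2$ then gives the remaining bounds.
\end{proof}

\section{The proof of Theorem \ref{main}}

\noindent\textit{Step 1. Global existence.} Enlarge $C_*$ so that $\cN(0)\le C_*$. Put $N=2C_*$ and $\eps_0=\eps_1(N,M)$. Let $[0,T_{\max})$ be the maximal interval of existence given by Proposition \ref{local}. Since $\cN$ is continuous, Proposition \ref{apriori} shows that $\cN\le C_*$ on this interval. If $T_{\max}$ were finite, Lemma \ref{lem-high} and Proposition \ref{local} would extend the solution beyond it. Hence $T_{\max}=\infty$, and \eqref{bounds} holds.

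All estimates of Sections 3.2--3.5 now hold on $[0,\infty)$, with $N$ fixed. Since $b\ge c$, \eqref{split} gives $\|\theta\|_\infty\le Ce^{-ct}$. Together with \eqref{udecay}, this proves \eqref{planar}. It also shows that $K\to1$ uniformly.

\smallskip\noindent\textit{Step 2. Convergence of the density.} The function $f$ is now bounded above and away from zero, and $\|f-1\|_{L^2}\le C$. By \eqref{EL} and the definition of $\cD$,
\[
\|w-F(\tau)\|_\infty\le C\int w|Z|\,d\xi\le C\big(\cD+\cD^{1/2}\big),\qquad\|f-1\|_\infty^2\le C\cD^{1/2}.
\]
Consider a sequence of times along which $\cD\to0$. After translation to their centers, the minimizers solve $\tau_\xi=F(\tau)+o(1)$. They therefore converge locally uniformly to $\bar\tau$. They are monotone with the same limits as $\bar\tau$, so the convergence is uniform on $\R$. Since $z=Vf^{-1/\gamma}$, along this sequence we have
\begin{equation}\label{zconv}
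\inf_Y\|z(t)-\bar V(\cdot-Y)\|_\infty\to0 .
\end{equation}
By \eqref{z} and \eqref{late}, the left side of \eqref{zconv} is Lipschitz in $t\ge1$. As $\cD$ is integrable on $(0,\infty)$, it follows that \eqref{zconv} holds as $t\to\infty$. The same is true for $v=Kz$.

We return to the variable $x_1$ through $dx_1=v\,d\xi$. On any bounded interval about the center, this change of variables converges to that of the profile. Outside a large such interval, both $\varrho$ and the translated profile are close to the same end state. Hence there are points $Y(t)$, now on the $x_1$-axis, such that
\begin{equation}\label{rhoconv}
\|\rho(t)-\bar\rho(\cdot-Y(t))\|_\infty\to0 .
\end{equation}

\smallskip\noindent\textit{Step 3. The shift.} Every translate of the profile has mass flux $-s$. Thus \eqref{bounds} gives $\|m+s\|\le C$. For $\ell\ge1$, put $\chi_\ell(x_1)=\chi((x_1-Y(t))/\ell)$. For $t\le t'\le t+1$, the equation $\partial_t\varrho+\partial_1m=0$ gives
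\[
\Big|\int\chi_\ell\big(\varrho(t')-\varrho(t)\big)dx_1\Big|=\Big|\int_t^{t'}\!\!\int\partial_1\chi_\ell\,(m+s)\,dx_1\,dt''\Big|\le C\ell^{-1/2}.
\]
On the other hand, since $\bar\rho$ is strictly monotone,
\[
\Big|\int\chi_\ell\big(\bar\rho(x_1-Y(t'))-\bar\rho(x_1-Y(t))\big)dx_1\Big|\ge c\min\{1,|Y(t')-Y(t)|\}.
\]
Use \eqref{rhoconv}, and let first $t\to\infty$ and then $\ell\to\infty$. We obtain
\begin{equation}\label{slow}
\sup_{t\le t'\le t+1}\big(|Y(t')-Y(t)|+\|\varrho(t')-\varrho(t)\|_\infty\big)\to0 ,
\end{equation}
where $\varrho$ is regarded as a function of $x_1$. Let $X$ interpolate the values $Y(n)$, $n\in\mathbb N$, by means of a smooth translation-invariant partition of unity. Then $X-Y\to0$ and $dX/dt\to0$.

\smallskip\noindent\textit{Step 4. Convergence of the velocity.} For $t\ge1$, \eqref{late} bounds $\|\partial_tu\|$ and $\|\nabla u\|$. By \eqref{i1},
\begin{equation}\label{holder}
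\|\av u(t')-\av u(t)\|_\infty\le C|t'-t|^{1/2}\qquad(t,t'\ge1).
\end{equation}
For $0<\eta\le1$, put $m_\eta(t,x_1)=\eta^{-1}\int_t^{t+\eta}(m+s)\,dt'$. This function is bounded in $L^2(\R)$. By \eqref{slow},
\[
\|\partial_1m_\eta\|_\infty=\eta^{-1}\|\varrho(t+\eta)-\varrho(t)\|_\infty\to0 .
\]
Since $\|m_\eta\|_\infty^3\le C\|m_\eta\|^2\|\partial_1m_\eta\|_\infty$, we get $m_\eta\to0$ uniformly. Moreover, $m=\varrho\av{u_1}+O(\|\widetilde u\|_\infty)$. Hence \eqref{planar}, \eqref{slow} and \eqref{holder} give
\[
\limsup_{t\to\infty}\|m(t)+s\|_\infty\le C\eta^{1/2}.
\]
As $\eta$ is arbitrary, $m\to-s$ uniformly. With \eqref{rhoconv} and $\bar u=-s/\bar\rho$, this proves that $u_1-\bar u(\cdot-X)\to0$ uniformly.

Finally, $\|\av{u'}\|_\infty^4\le C\|\partial_1\av{u'}\|^2$ is integrable on $(1,\infty)$ by \eqref{kin}. It is uniformly continuous in time by \eqref{holder}, so it tends to zero. Together with \eqref{planar}, this proves \eqref{conv} and completes the proof of Theorem \ref{main}. \qed

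\begin{proof}[Proof of Corollary \ref{cor}]
In the variables $(t/\nu,x/\nu)$, the system is \eqref{ns} in $\Omega_\eps$ with $\eps=1/\nu$. The perturbation becomes $(\phi,\psi)(x/\eps)$ or $(\phi,\psi)(x_1,x'/\eps)$. Apply the embedding $H^2\subset L^\infty$ on the unit cells of $\Omega_1$. In both cases it shows that the sum in \eqref{data} is at most a fixed multiple of $\|(\phi,\psi)\|_{H^2(\Omega_1)}^2$. The quantity $\eps\|\nabla u_0\|$ is bounded uniformly in $\eps$, and $\rho_0\ge\rho_++\inf\phi>0$. Thus \eqref{data} holds with $M$ independent of $\nu$, and Theorem \ref{main} applies for $\nu\ge1/\eps_0$.
\end{proof}

\end{document}
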